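\documentclass{amsart}
\usepackage{amssymb,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Diff}{\mathsf{Diff}}
\newcommand{\OB}{\mathsf{OB}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Exotic nine-spheres from diffeomorphisms of the four-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how a diffeomorphism of the $4$-sphere acts on the space of unordered pairs of distinct points in $\R^4$, the manifold that indexes the second layer of the Goodwillie--Weiss tower. This $8$-manifold has a string structure, and we show that the bordism class of the action defines a homomorphism from $\pi_0\Diff^+(S^4)$ to $\Omega_9^{\mathrm{String}}\cong\Theta_9/bP_{10}$.

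We compute this homomorphism on every barbell diffeomorphism with unlinked cuffs. It sends Watanabe's theta diffeomorphism to the exotic sphere $\nu^3$. Thus a diffeomorphism of $S^4$ can induce a diffeomorphism in dimension eight which is not even pseudo-isotopic to the identity, and which is detected by topological modular forms.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The aim of this paper is to construct exotic spheres of dimension nine from diffeomorphisms of the sphere of dimension four. We let a diffeomorphism act on pairs of points, close up the mapping torus, and take its bordism class. The outcome is a torsion invariant of the smooth mapping class group of $S^4$, defined without gauge theory and computable by cut and paste.

Configuration spaces are the basic input of embedding calculus. Those of a manifold $M$ form a right module $\mathbb{E}_M$ over the framed little disks operad, and the Goodwillie--Weiss tower filters the target of the comparison map
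\[
\mathsf{Emb}(M,N)\longrightarrow \mathsf{Map}(\mathbb{E}_M,\mathbb{E}_N)
\]
by the number of points \cite{BW}. A dendroidal account of the tower and its layers is given by Barata \cite{Barata}. The central problem is to decide how much smooth topology the configuration spaces retain. The following answers are relevant here.
\begin{itemize}
\item The comparison map is an equivalence in codimension at least three \cite{GK,GW}, and in dimension at most two \cite{KK}.
\item In high dimensions, the modules $\mathbb{E}_M$ distinguish many exotic spheres \cite{KKM}.
\item In dimension four, they depend only on the formal smooth structure \cite{KnK}. Nevertheless, Watanabe \cite{Wat} used configuration space integrals to find non-trivial rational homotopy groups of $\Diff_\partial(D^4)$ in positive degrees; see also \cite{LX}.
\end{itemize}

In degree zero these integrals vanish. Watanabe's construction still produces a class $\theta\in\pi_0\Diff^+(S^4)$, the \emph{theta diffeomorphism}, which has order at most two by work of Gay--Hartman, Gay and Kosanovi\'c \cite{GH,Gay,Kos}. Gabai, Gay and Hartman \cite{GGH} have announced a Cerf-theoretic proof that $\pi_0\Diff^+(S^4)$ is non-zero; see \cite{GaH} for the relation between loops of spheres and $\theta$. Kang, Park and Taniguchi \cite{KPT} have proved that this group is non-zero, by applying families Seiberg--Witten theory to a branched covering involution.

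Every orientation-preserving diffeomorphism of $S^4$ is pseudo-isotopic to the identity, so its mapping torus is the standard $S^1\times S^4$. The bordism invariants of high-dimensional topology therefore appear to be of no use. We will see that this changes on passing to configuration spaces.

\medskip
\noindent\textbf{A homomorphism to the group of exotic spheres}

Let $C\cong\R^5\times\RP^3$ be the space of unordered pairs of distinct points in $\R^4$. The left-invariant framing of $\RP^3=SO(3)$ gives it a string structure. A compactly supported diffeomorphism $f$ of $\R^4$ acts on $C$, though not with compact support. We correct the action near the diagonal and near infinity, and obtain a compactly supported diffeomorphism $\hat f$ of $C$. The open book with monodromy $\hat f$ is a closed string $9$-manifold. Let $\kappa(f)$ be its bordism class.

\medskip
\noindent\textbf{Theorem \ref{thm:kappa}.} \textit{The class $\kappa(f)$ is independent of all choices, and defines a homomorphism}
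\[
\kappa\colon \pi_0\Diff^+(S^4)\cong\pi_0\Diff_c(\R^4)\longrightarrow \Omega_9^{\mathrm{String}}\cong\Theta_9/bP_{10}\cong\pi_9\,\mathrm{tmf}.
\]

Here $\Theta_9/bP_{10}\cong(\Z/2)^2$ is the group of homotopy $9$-spheres modulo those that bound parallelizable manifolds. It contains the non-zero class $\nu^3$, where $\nu$ is the quaternionic Hopf map.

\medskip
\noindent\textbf{The value on barbell diffeomorphisms}

Take the two-component unlink of $2$-spheres in $\R^4$, and let $F$ be the free group on its meridians $x,y$. An arc from the first sphere to the second, representing $w\in F$, determines a \emph{barbell diffeomorphism} $\beta_w$ in the sense of Budney and Gabai \cite{BG}. Initial powers of $x$ and final powers of $y$ can be unwound, so we may assume that $w\in[F,F]$. Let $\mu(w)$ be the image of $w$ in $[F,F]/[F,[F,F]]\cong\Z$.

\medskip
\noindent\textbf{Theorem \ref{thm:barbell}.} \textit{For every $w\in[F,F]$ we have $\kappa(\beta_w)=\mu(w)\,\nu^3$.}

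\medskip
\noindent\textbf{Corollary \ref{cor:theta}.} \textit{We have $\kappa(\theta)=\nu^3$. In particular, for any choices, $\hat\theta$ is not pseudo-isotopic to the identity of $\R^5\times\RP^3$ with compact support, and $\theta$ generates a direct summand $\Z/2$ of $\pi_0\Diff^+(S^4)$.}

\medskip
Let us explain where $\nu^3$ comes from. On ordered pairs, the string structure pulled back from $C$ differs from that of $\R^4\times\R^4$ by the class in $H^3$ which computes linking numbers. A circle and a $2$-sphere that link once therefore give a copy of $S^1\times S^2$ with bordism class $\nu$. The theta graph has three edges, each of which records one such linking, and the three contributions multiply.

The contribution of this paper is the homomorphism $\kappa$ and its computation. We claim no priority for the weaker statement that $\theta$ is not isotopic to the identity. Our results also fall short of deciding whether the comparison map of embedding calculus detects $\theta$, because $\kappa$ uses the smooth structure of $C$ as well as its homotopy type. We do not know the value of $\kappa$ on the class of \cite{KPT}.

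The cut-and-paste argument is modelled on those of Kuperberg--Thurston \cite{KT}, Lescop \cite{Les} and Watanabe \cite{Wat} for configuration space integrals, with a string structure in place of a propagator. Lemma \ref{lem:cubic} is a cubic analogue of Brown's formula for the Kervaire invariant under a change of framing \cite{Brown}. Lemma \ref{lem:twist} uses the circle transfer as in the study of Lie groups as framed manifolds \cite{Ossa}.

\subsection*{Notation}
\begin{itemize}
\item Manifolds are smooth and oriented, and (co)homology is integral unless stated otherwise.
\item $\Diff_c$ denotes compactly supported diffeomorphisms. We use the standard isomorphism $\pi_0\Diff_c(\R^4)\cong\pi_0\Diff^+(S^4)$.
\item $\Omega_n$ and $\Omega_n(X)$ denote string bordism. Spheres carry their bounding string structures unless stated otherwise.
\item $\widetilde C(M)$ and $C(M)$ are the spaces of ordered and unordered pairs of distinct points in $M$. We write $\widetilde C=\widetilde C(\R^4)$ and $C=C(\R^4)$.
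\item The letter $Q$ stands for either $\RP^3$ or $S^3$.
\item The labels (A1)--(A5) refer to the classical results stated in the appendix.
\end{itemize}

\section{String bordism classes of diffeomorphisms}

In this section we attach a bordism class to a diffeomorphism of a string manifold. We also prove the two lemmas that will evaluate such classes.

\subsection{String structures and their twists}

A string structure on a manifold $P$ is a lift of its stable tangent bundle to the $7$-connected cover of $BSO$. The fibre of this cover has two non-zero homotopy groups, $\Z/2$ in degree $1$ and $\Z$ in degree $3$. Hence the obstructions to extending an isomorphism of string structures from a closed subspace $Z$ to $P$ lie in
\begin{equation}\label{eq:obs}
H^1(P,Z;\Z/2)\qquad\text{and}\qquad H^3(P,Z).
\end{equation}
If $H^0(P,Z;\Z/2)=0$, then the homotopy classes of extensions, when there are any, form a torsor over $H^2(P,Z)$. The same holds with compact supports.

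For $\omega\in H^3(N)$ we write $N^\omega$ for the string manifold $N$ with its structure twisted by $\omega$. If $N$ is closed, the class of $N^\omega$ depends only on that of $(N,\omega)$ in $\Omega_*(K(\Z,3))$. Twisting is compatible with products. Twisting a closed connected $3$-manifold by a generator adds $\pm\nu$ to its class.

\begin{lemma}\label{lem:cubic}
Let $Y^5$ and $A^4$ be closed string manifolds, with classes
\[
b_1,b_2\in H^2(Y),\quad b_3\in H^1(Y),\qquad a_1,a_2\in H^1(A),\quad a_3\in H^2(A).
\]
For $i=1,2$ put $y_i=[(Y\times S^1)^{b_i\times u}]\in\Omega_6$, where $u$ generates $H^1(S^1)$.
\begin{enumerate}[label=(\alph*)]
\item If $y_1=y_2=0$ and $\omega=\sum_i b_i\times a_i$, then
\[
[(Y\times A)^\omega]=\langle b_1b_2b_3,[Y]\rangle\,\langle a_1a_2a_3,[A]\rangle\,\nu^3 .
\]
\item Replacing $Y$ by $Y^\alpha$, for $\alpha\in H^3(Y)$, adds $\langle\alpha b_i,[Y]\rangle\,\nu^2$ to $y_i$.
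\end{enumerate}
\end{lemma}

\begin{proof}
Both sides of (a) are bilinear functions of
\[
[Y]\in\Omega_5(\CP^\infty\times\CP^\infty\times S^1)\qquad\text{and}\qquad [A]\in\Omega_4(S^1\times S^1\times\CP^\infty).
\]
By (A1) we have $\Omega_3(\CP^\infty)=\Omega_3$ and $\Omega_2(\CP^\infty)=\Omega_2\oplus\Z$. Splitting off the circles, we see that it suffices to treat four kinds of manifolds $A$.
\begin{itemize}
\item If $a_1=a_2=0$, then the left side depends on $Y$ only through its class in $\Omega_5(S^1)=\Omega_5\oplus\Omega_4=0$.
\item If $A=S^1\times N^3$ with $a_i=u$ for one $i\le2$, and the other two classes zero, then the left side is $y_i[N]=0$.
\item If $A=S^1\times S^1\times N^2$ with $a_1,a_2$ the generators and $a_3=0$, then the left side lies in $\Omega_7\cdot[N]=0$.
\item Otherwise $A=S^1\times S^1\times S^2$ with its three generators.
\end{itemize}
The right side vanishes in the first three cases. In the last case, if some $b_i$ is zero, then $(Y\times A)^\omega$ has an untwisted sphere as a factor, and both sides vanish. By the stable splitting of a product, such classes together with $S^2\times S^2\times S^1$ generate the group containing $[Y]$. For $Y=S^2\times S^2\times S^1$, the manifold $(Y\times A)^\omega$ is a product of three copies of $S^1\times S^2$, each twisted by a generator. Its class is $\nu^3$, and signs do not matter since $2\nu^3=0$.

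For (b), the same splitting shows that $\Omega_6(K(\Z,3)\times K(\Z,3))$ is generated by $S^3\times S^3$ and by classes coming from one factor. So every closed string $6$-manifold satisfies
\[
[N^{\omega+\omega'}]-[N^{\omega}]-[N^{\omega'}]+[N]=\langle\omega\omega',[N]\rangle\,\nu^2 .
\]
Apply this to $N=Y\times S^1$, $\omega=\alpha\times1$ and $\omega'=b_i\times u$, noting that $N$ and $N^\omega$ bound.
\end{proof}

\subsection{The open book of a diffeomorphism}

\begin{definition}
Let $(P,s)$ be a string $m$-manifold. A \emph{lift} of a diffeomorphism $h$ of $P$ is an isomorphism $h^*s\cong s$. A \emph{string diffeomorphism} is a diffeomorphism together with a lift, both equal to the identity outside a compact set.

If $\partial P=\emptyset$, choose a compact codimension zero submanifold $P_0$, the \emph{page}, whose interior contains this compact set. The \emph{open book} of $h$ is
\[
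\OB(h)=T(h|_{P_0})\cup(\partial P_0\times D^2),
\]
where $T$ denotes the mapping torus. The lift and the bounding structure on the circle make $\OB(h)$ a string manifold. We write $[h]\in\Omega_{m+1}$ for its class.
\end{definition}

\begin{lemma}\label{lem:book}
The class $[h]$ does not depend on the page, and it is additive under composition. Moreover:
\begin{enumerate}[label=(\alph*)]
\item If $h$ extends to a string diffeomorphism of a string manifold $R$ with $\partial R=P$, then $[h]=0$.
\item Suppose that $P=O\cup_H R$ and $P'=O\cup_H R'$, where $H$ is the common boundary. If $h$ and $h'$ are products near $H$ and agree on $O$, together with their lifts, then $[h]-[h']$ is the class of $h\cup h'$ on $R\cup_H-R'$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), choose a compact submanifold with corners $R_0\subset R$ which is a neighbourhood of the support and meets $P$ in $P_0$. Let $\partial_1R_0$ be the rest of its boundary. The union of the mapping torus on $R_0$ with $\partial_1R_0\times D^2$ is a string manifold bounded by $\OB(h)$.

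Applying (a) to $P\times[0,1]$ gives independence of the page. Applying it to the union of $P\times[0,1]$ and $-P'\times[0,1]$ along $O\times\{1\}$ gives (b). For additivity, form the $P_0$-bundle over a pair of pants $\Pi\subset S^2$ with the two given monodromies, and attach $\partial P_0\times D^3$ along $\partial P_0\times\Pi$.
\end{proof}

In particular, $[h]$ depends only on a neighbourhood of the support of $h$ and its lift. Our main example is $P=C\cong\R^5\times\RP^3$. Since $H^i_c(C)=0$ for $i\le4$ with any coefficients, every $h\in\Diff_c(C)$ has a compactly supported lift, unique up to homotopy, and these lifts extend over pseudo-isotopies. Thus $h\mapsto[h]$ is a homomorphism $\Diff_c(C)\to\Omega_9$, invariant under compactly supported pseudo-isotopy.

The next lemma will dispose of all the terms coming from the ends of $C$.

\begin{lemma}\label{lem:kervaire}
Let $K$ be the interior of a compact simply connected $5$-manifold with non-empty boundary, and let $G\in\Diff_c(K)$. Suppose that $K\times Q$ has a string structure and that $G\times\id$ has a compactly supported lift. Suppose also that there is an open set $K_0\subset K$ such that
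\begin{enumerate}[label=(\roman*)]
\item $H_3(K_0;\Z/2)\to H_3(K;\Z/2)$ is surjective, and
\item $K_0\times\{\mathrm{pt}\}$ embeds in $\R^5$ as a string manifold.
\end{enumerate}
Then $[G\times\id]=0$. This applies in particular to $K=\R^5$.
\end{lemma}

\begin{proof}
Let $Z=\OB(G)$, formed with a large page which is a deformation retract of $K$. Then $\OB(G\times\id)=Z\times Q$. As $Z$ is simply connected, the groups $H^1(Z\times Q;\Z/2)$ and $H^3(Z\times Q)$ are the direct sums of those of the factors. So the string structure on $Z\times Q$ is a product, and it suffices to show that $[Z]=0$.

Let $I\subset H_3(Z;\Z/2)$ be the image of the homology of a page. By duality, $I^\perp$ is the image of the homology of the complement of that page. The complement retracts onto another page, so $I^\perp=I$. By (i) and (ii), the classes in $I$ are carried by an open subset of $Z$ which embeds in $S^6$ as a string manifold. By (A4) the Kervaire form vanishes on $I$. Its Arf invariant is therefore zero, and $[Z]=0$.
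\end{proof}

\section{The configuration space invariant}

We now construct $\hat f$ and prove that its class does not depend on the choices made. Throughout, equivariance refers to the involution of $M\times M$ that exchanges the factors.

\subsection{Straightenings and tapers}

A \emph{diagonal chart} on a $4$-manifold $M$ is an equivariant tubular neighbourhood $\iota(z,v)\in M\times M$ of the diagonal, defined for $z\in M$ and small $v\in\R^4$. Here $\iota(z,0)=(z,z)$ and the involution acts by $v\mapsto-v$. The derivative in $v$ is a framing of $M$, which we require to be oriented. The \emph{standard chart} on $\R^4$ is $(z+v,z-v)$. It gives our identification $C\cong\R^5\times\RP^3$.

\begin{definition}
A \emph{straightening} of $f\in\Diff_c(M)$ is an equivariant diffeomorphism $g$ of $M\times M$ such that
\begin{itemize}
\item $g$ is obtained from $f\times f$ by a compactly supported equivariant isotopy which is constant on the diagonal, and
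\item $g\,\iota(z,v)=\iota(f(z),v)$ near the diagonal.
\end{itemize}
\end{definition}

In a diagonal chart, the normal derivative of $f\times f$ is the map $Df\colon M\to GL_4^+(\R)$ defined by the framing. By the uniqueness of equivariant tubular neighbourhoods, a compactly supported null-homotopy of $Df$ gives a straightening. If $f$ and the null-homotopy are supported in an open set $U$, the isotopy can be supported in $U\times U$.

\begin{lemma}\label{lem:derivative}
For every $f\in\Diff_c(\R^4)$, the class $[Df]\in\pi_4SO(4)$ is zero. Hence $f$ has a straightening.
\end{lemma}

\begin{proof}
For $z\in\R^4$ and $r>0$, consider the self-map of $S^3$ given by
\[
u\longmapsto\frac{f(z+ru)-f(z-ru)}{|f(z+ru)-f(z-ru)|}.
\]
As $r\to0$ it tends to the action of $Df_z$, and as $|z|+r\to\infty$ it tends uniformly to the identity. So $[Df]$ maps to zero in $\pi_4\mathsf{Map}(S^3,S^3)$. By (A5) it is zero.
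\end{proof}

Fix $f\in\Diff_c(\R^4)$, a diagonal chart and a straightening $g$. Let $B$ be an open ball of radius $R$ about the origin, such that $f$ is supported in $B$ and the straightening isotopy in $B\times B$. For small $\varepsilon>0$, the manifold $C$ contains two disjoint \emph{collars} $B\times[0,\infty)\times Q$, namely
\begin{align*}
(z,t,\pm u)&\longmapsto\iota(z,\varepsilon e^{-t}u) &&\text{for }Q=\RP^3,\\
(z,t,u)&\longmapsto\{z,(2R+t)u\} &&\text{for }Q=S^3.
\end{align*}
On both collars, and slightly beyond $t=0$, the diffeomorphism of $C$ induced by $g$ is $f\times\id$. The part of its support outside the open collars is compact.

\begin{definition}
A \emph{taper} of $f$ is a compactly supported diffeomorphism $G$ of $B\times[0,\infty)$ which equals $f\times\id$ near $t=0$. Tapers exist by (A3). We choose one for each collar, and define $\hat f\in\Diff_c(C)$ to be $G\times\id_Q$ on the collars and $g$ elsewhere. We put $\kappa(f)=[\hat f]\in\Omega_9$.
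\end{definition}

\subsection{Independence of the choices}

The main issue is the choice of straightening. A compactly supported map $\gamma\colon\R^5\to SO(4)$ defines a diffeomorphism $t_\gamma(p,\pm u)=(p,\pm\gamma(p)u)$ of $C\cong\R^5\times\RP^3$.

\begin{lemma}\label{lem:twist}
We have $[t_\gamma]=0$ for every $\gamma\in\pi_5SO(4)$.
\end{lemma}

\begin{proof}
The open book of $t_\gamma$ is the $\RP^3$-bundle over $S^6$ with clutching map $\gamma$. Its string structure is the unique one which restricts to the left-invariant framing on a fibre. By (A5) and additivity, it suffices to take $\gamma=\eta^2\in\pi_5S^3$, with $S^3$ acting by left or by right multiplication.

In the first case, our bundle is pulled back along $\eta^2\colon S^6\to S^4$ from the principal $SO(3)$-bundle $\RP^7\to S^4$. The left-invariant framing trivializes its vertical tangent bundle. Pulling back therefore defines a map of $\pi_*^s$-modules $\pi^s_*(S^4_+)\to\Omega_{*+3}$, and $[t_\gamma]\in\eta^2\,\Omega_7=0$.

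In the second case, inversion turns the action into left multiplication and the framing into a right-invariant one. Consider the subgroups $\{\pm1\}\subset U(1)\subset SU(2)\subset SU(3)$. Our bundle is now pulled back along $\eta\colon S^6\to S^5$ from
\[
L=SU(3)/\{\pm1\}\longrightarrow SU(3)/SU(2)=S^5 .
\]
A right-invariant framing of $SU(3)$ descends to $L$. Along the fibre $SU(2)/\{\pm1\}$ it consists of a right-invariant framing of that fibre, together with vectors projecting to a fixed frame of $S^5$. Arguing as before, $[t_\gamma]=\eta[L]$.

It remains to show that $[L]=0$ in $\Omega_8$. The framing also descends to a stable framing of the $7$-manifold $N=SU(3)/U(1)$. If $\lambda$ is the line bundle of $SU(3)\to N$, then $L$ is the circle bundle of $\lambda^{\otimes2}$. So $[L]=\tau[N,\lambda^{\otimes2}]$, where $\tau\colon\pi_7^s(\CP^\infty_+)\to\pi_8^s$ is the circle transfer.

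Write $[N,\lambda]=[N]+y$, with $y$ in the reduced group $\pi_7^s(\CP^\infty)$. In the Atiyah--Hirzebruch spectral sequence for this group, $H_2(\CP^\infty;\pi_5^s)$ is zero, and $H_6(\CP^\infty;\pi_1^s)$ is killed because $\mathrm{Sq}^2(c_1^3)=c_1^4$. So the group is a quotient of $H_4(\CP^\infty;\pi_3^s)$, and the squaring map of $\CP^\infty$ acts on it by $4$. Since $2\pi_8^s=0$, we get
\[
[L]=\eta[N]+4\tau(y)=\eta[N]\in\eta\,\Omega_7=0. \qedhere
\]
\end{proof}

\begin{theorem}\label{thm:kappa}
The class $\kappa(f)$ is independent of all choices, and defines a homomorphism $\kappa\colon\pi_0\Diff_c(\R^4)\to\Omega_9$.
\end{theorem}

\begin{proof}
Changing a taper composes $\hat f$ with $G'\times\id_Q$, where $G'$ is a compactly supported diffeomorphism of $B\times(0,\infty)\cong\R^5$. This has no effect, by Lemma \ref{lem:kervaire}. In particular, we may move the tapers as far along the collars as we like. Independence of $B$ and $\varepsilon$ follows.

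Next, use the standard chart, and let $g$ and $g'$ be two straightenings. Then $g^{-1}g'$ is the identity near the diagonal. It is joined to the identity by a compactly supported equivariant isotopy which fixes the diagonal. The normal derivatives along this isotopy define a class $\gamma\in\pi_5SO(4)$. By the parametrized uniqueness of tubular neighbourhoods, $g^{-1}g'$ is isotopic to $t_\gamma^{\pm1}$ in $\Diff_c(C)$. If the tapers lie beyond its support, then replacing $g$ by $g'$ composes $\hat f$ with $g^{-1}g'$. This has no effect, by Lemma \ref{lem:twist}.

Any two oriented framings of $\R^4$ are homotopic. So over a given ball, any diagonal chart is carried to the standard one by a compactly supported equivariant isotopy fixing the diagonal. Conjugating by it changes $\hat f$ by an isotopy. This gives independence of the chart.

Along an isotopy of $f$, straightenings and tapers can be chosen continuously, so $\hat f$ changes by an isotopy. Finally, composites of straightenings and tapers are straightenings and tapers of the composite. Hence $\kappa$ is additive.
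\end{proof}

\section{Barbell diffeomorphisms via configuration spaces}

The taper of a barbell diffeomorphism is not explicit, so we will not compute $\kappa$ directly. Instead we implant one diffeomorphism along two different embeddings, and compute the difference.

\subsection{Two embeddings of a handlebody}

We recall what we need from \cite[Section 5]{BG}. The \emph{barbell} $\mathcal{B}=(S^2\times D^2)\natural(S^2\times D^2)$ is the complement of two standard arcs in $D^4$. It is a regular neighbourhood of two spheres $S_1,S_2$, the \emph{cuffs}, joined by an arc, the \emph{bar}. Spinning one of the removed arcs around the other gives a diffeomorphism $\beta$ of $\mathcal{B}$, supported in its interior. If $D_i$ is a normal disk of $S_i$, then
\begin{equation}\label{eq:variation}
\beta(D_1)-D_1=\pm S_2\quad\text{and}\quad\beta(D_2)-D_2=\mp S_1\qquad\text{in }\pi_2\mathcal{B}=H_2(\mathcal{B}).
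\end{equation}
An embedding of $\mathcal{B}$ in a $4$-manifold implants $\beta$ there. The resulting isotopy class depends only on the oriented cuffs and the bar. The diffeomorphism $\beta_1$ of $\R^4$, with trivial bar word, is isotopic to the identity by construction.

Fix $w\in[F,F]$ and a large open ball $B$. Let $W_0\subset\R^4$ be the union of $\R^4\setminus B$, a closed regular neighbourhood of the barbell with trivial bar word, and a tube joining them. The complement of $W_0$ has fundamental group $F$. Let $W$ be the abstract manifold obtained by attaching a $1$-handle to $W_0$, with both feet near the middle of the bar. Then $\partial W\cong\#^3(S^1\times S^2)$.

For $j\in\{1,w\}$, let $e_j\colon W\to\R^4$ be an embedding which is the inclusion on $W_0$, and for which the core of the handle represents $j\in F$. Since $\pi_1SO(3)\to\pi_1SO(4)$ is an isomorphism, we can arrange that $e_1$ and $e_w$ induce framings of $W$ which are homotopic relative to $W_0$. We will use the following notation.
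\begin{itemize}
\item $A_j=\R^4\setminus e_j(\operatorname{int}W)$. By Alexander duality it has the homology of $S^1\vee S^1\vee S^2$. We put $A=A_w\cup_{\partial W}-A_1$.
\item $V\simeq S^2\vee S^2\vee S^1$ is an open regular neighbourhood of the two cuffs, the bar, and a second bar which runs once over the handle. Its closure lies in the interior of $W$ and misses $\R^4\setminus B$.
\item $V'$ is a smaller regular neighbourhood, with closure in $V$.
\item $V_0$ is an open regular neighbourhood of the cuffs and the first bar, with closure in $V\cap\operatorname{int}W_0$.
\end{itemize}
The two bars give two implantations $\beta,\beta'\in\Diff_c(V')$. We put $f=\beta'\beta^{-1}$, and write $f_j\in\Diff_c(\R^4)$ for its implantation along $e_j$. Then $f_w$ is isotopic to $\beta_w$, and $f_1$ is isotopic to the identity. Finally, let $Y=\OB(f)$, formed with a page which is a deformation retract of $V$.

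\begin{lemma}\label{lem:local}
The diffeomorphism $f$ has the following properties.
\begin{enumerate}[label=(\alph*)]
\item $Df$ has a null-homotopy supported in $V'$.
\item The cycles $f(D_i)-D_i$ are null-homologous in $V'$.
\item $H_*(Y)$ is torsion-free, and $H^i(Y)\cong H^i(V)$ for $i\le2$. If $b_1,b_2,b_3$ are dual to the two cuffs and the circle of $V$, then $\langle b_1b_2b_3,[Y]\rangle=\pm1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Relative to its boundary, $\mathcal{B}$ has two $2$-cells and one $4$-cell. Since $\pi_2SO(4)=0$, all oriented framings of $\mathcal{B}$ are homotopic, and $D\beta$ is homotopic to a map supported in a ball. Embedding $\mathcal{B}$ in $\R^4$ and applying Lemma \ref{lem:derivative} shows that this map is null. This proves (a).

Both $\beta$ and $\beta'$ act trivially on $\pi_2V'$, since every class comes from the boundary. By \eqref{eq:variation} we have, up to sign and the action of $\pi_1$,
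\[
f(D_1)-D_1=(t-1)S_2\quad\text{and}\quad f(D_2)-D_2=(t^{-1}-1)S_1\qquad\text{in }\pi_2V',
\]
where $t$ generates $\pi_1V'$. This proves (b).

The manifold $Y$ is obtained from the page by attaching two $3$-cells along these classes, then a $4$-cell and a $5$-cell. Together with Poincar\'e duality, this gives the first two claims of (c). The first $3$-cell is attached by the Whitehead product of $t$ and $S_2$, so it extends the wedge $t\vee S_2$ to a map $S^1\times S^2\to Y$. The resulting homology class meets $S_1$ once and $S_2$ zero times, as $D_1$ does. So it is Poincar\'e dual to $\pm b_1$, and $b_2b_3$ takes the value $\pm1$ on it.
\end{proof}

\subsection{Localizing the string structure}

We need two lemmas. The first says that the two embeddings induce the same string structure on $C(W)$. The second says that $f$ disturbs this structure only on pairs which meet its support. Let $s$ denote the string structure of $C$.

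\begin{lemma}\label{lem:same}
The string structures $e_w^*s$ and $e_1^*s$ on $C(W)$ are isomorphic relative to $C(W_0)$.
\end{lemma}

\begin{proof}
We may pass to interiors and replace $W_0$ by the complement of the cocore $D^3$ of the $1$-handle. Let $C'\subset C(W)$ be the open set of pairs with at most one point on $D^3$. The pairs with exactly one such point form a two-sided hypersurface in $C'$, homotopy equivalent to $W_0$. Hence $H^k(C',C(W_0))\cong H^{k-1}(W_0)$, with any coefficients. The complement of $C'$ is $C(D^3)$, which has codimension two. As $H^1(W_0)=0$, we obtain an exact sequence
\[
0\longrightarrow H^3(C(W),C')\longrightarrow H^3(C(W),C(W_0))\longrightarrow H^2(W_0),
\]
and an injection $H^1(C(W),C(W_0);\Z/2)\to H^0(W_0;\Z/2)$. By excision, the first group in the sequence depends only on a neighbourhood of $D^3$.

For $i=1,2$, let $W^i\subset W$ and $W_0^i\subset W_0$ be obtained by deleting the $2$-handle of the cuff other than $S_i$. The same description applies to them, and $H^2(W_0)\cong H^2(W_0^1)\oplus H^2(W_0^2)$. So the obstructions \eqref{eq:obs} vanish if they vanish for both pairs $(C(W^i),C(W_0^i))$.

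The complement of $W_0^i$ in $\R^4$ has fundamental group $\Z$, in which $w$ is trivial. Homotopic arcs in a $4$-manifold are isotopic, and we have matched the framings. So the restrictions of $e_w$ and $e_1$ to $W^i$ are isotopic relative to $W_0^i$, and the obstructions vanish.
\end{proof}

Pull back the standard chart along $e_1$, to get a diagonal chart near $\overline V$. By Lemma \ref{lem:local}(a), there is a straightening $g$ of $f$ whose isotopy is supported in $V'\times V'$. It extends to a straightening $g_1$ of $f_1$.

Because the framings match, the image of our chart under $e_w$ extends to a diagonal chart on $\R^4$ which is isotopic to the standard one relative to $\overline V_0$. With this chart, $g$ also extends to a straightening $g_w$ of $f_w$.

\begin{lemma}\label{lem:lift}
Let $X=\R^4\setminus e_1(V')$. The diffeomorphism $g_1$ of $C$ has a lift which is the identity on $C(X)$. For $p\in\partial W$, the restriction of this lift to $V\times\{p\}$ can be changed by any element of $H^2_c(V)$.
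\end{lemma}

\begin{proof}
We have $H_1(C(X))=H_1(X)\oplus\Z/2$, while $H_1(C)=\Z/2$ and $H_2(C)=0$. So $H_1(C,C(X))=0$, and $H_2(C,C(X))\cong H_1(X)$ is free on the two disks $D_i\times\{p\}$. It follows that $H^2(C,C(X))\to H^2_c(V)$ is an isomorphism, so the second claim follows from the first. It also follows that the only obstruction to the lift lies in $H^3(C,C(X))$, and that this group is torsion-free. We may therefore evaluate the obstruction on relative cycles in the double cover $(\widetilde C,\widetilde C(X))$.

On $\widetilde C$, the structure $s$ is that of $\R^4\times\R^4$ twisted by a generator $\omega_0$ of $H^3(\widetilde C)\cong\Z$. Indeed, the left-invariant framing of $S^3$ differs from its bounding framing by a generator of $\pi_3SO$. The value of $\omega_0$ on a product of two disjoint cycles is their linking number, up to sign.

The diffeomorphism $g_1$ is isotopic to $f_1\times f_1$ relative to $\widetilde C(X)$. By Lemma \ref{lem:local}(a), the latter preserves the framing of $\R^4\times\R^4$ up to homotopy relative to $\widetilde C(X)$. So the value of the obstruction on a relative $3$-cycle $z$ is
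\[
\pm\langle\omega_0,(f_1\times f_1)_*z-z\rangle .
\]
The boundary map identifies $H_3(\widetilde C,\widetilde C(X))$ with $H_2(\widetilde C(X))=H_2(X\times X)$. Up to exchanging the factors, it is thus enough to consider two kinds of cycles.
\begin{itemize}
\item $z=c\times\{q\}$, where $c$ is a $3$-chain with boundary in $X$ and $q$ is far away. The value is the linking number of $f_1(c)-c$ with $q$, which is zero.
\item $z=D_i\times m$, where $m$ is a meridian of a cuff, lying in the interior of $X$. The value is the linking number of $f_1(D_i)-D_i$ with $m$, which is zero by Lemma \ref{lem:local}(b). \qedhere
\end{itemize}
\end{proof}

\subsection{A cut-and-paste decomposition}

We can now cancel the parts of $\hat f_w$ and $\hat f_1$ that lie in $C(W)$.

\begin{proposition}\label{prop:scissors}
Each lift as in Lemma \ref{lem:lift} gives a string structure on $Y\times A$ such that
\[
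\kappa(f_w)-\kappa(f_1)=[Y\times A].
\]
On the product of a page with $A_j$, this structure is induced by the inclusion $e_j(V)\times A_j\subset\widetilde C$. Changing the lift can twist its restriction to $Y\times\{p\}$ by any element of $H^3(Y)$.
\end{proposition}

\begin{proof}
Choose $\varepsilon$ so small that the collars over $\overline V$ lie in $C(\operatorname{int}W)$, those over $V_0$ lie in $C(W_0)$, and no pair in the collars over $\partial V$ meets $\overline{V'}$. Remove from $C(W)$ the sets
\[
V\times(0,\infty)\times Q\qquad\text{and}\qquad\partial V\times[0,\infty)\times Q
\]
for both collars, and all pairs which meet $\partial W$ but not $V$. What remains is a manifold $O$ with boundary
\[
H=(V\times\partial W)\sqcup(V\times\RP^3)\sqcup(V\times S^3).
\]
The diffeomorphism $g$ preserves $O$ and equals $f\times\id$ near $H$. Identify the two string structures on $O$ by Lemma \ref{lem:same}, and give $g$ the chosen lift. Both $g$ and its lift are supported in the set $\Sigma$ of pairs in $O$ which meet $\overline{V'}$, and $\Sigma$ is compact.

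For large $T$, put
\[
K_j=\bigl(e_j(V)\times[0,\infty)\bigr)\cup\bigl(B\times(T,\infty)\bigr).
\]
This is a contractible $5$-manifold with boundary $V$. Choose a taper $G_j$ of $f_j$ which equals $f_j\times\id$ for $t\le T+1$, so that it is supported in $K_j$. Form the manifold
\[
P_j=O\cup_H\bigl((V\times A_j)\sqcup(K_j\times\RP^3)\sqcup(K_j\times S^3)\bigr).
\]
It has a compactly supported diffeomorphism $h_j$, given by $g$, $f\times\id$ and $G_j\times\id$ on the respective pieces. It also has an evident codimension zero immersion in $C$, along which we pull back $s$.

The lift extends from $O$ to $P_j$ with compact support. Indeed, the interiors of $V\times A_j$ and $K_j\times Q$ have no compactly supported cohomology in degrees at most $3$, by Poincar\'e duality and the K\"unneth formula.

For large $T$, the parts $t>T$ of the collars miss the compact sets $\Sigma$ and $\overline V\times A_j$. The immersion is then injective on the support of $h_j$ and its lift, hence on a neighbourhood of it. There it identifies $h_j$ with $\hat f_j$. So $\kappa(f_j)=[h_j]$, and Lemma \ref{lem:book}(b) gives
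\[
\kappa(f_w)-\kappa(f_1)=[f\times\id_A]+[G\times\id_{\RP^3}]+[G\times\id_{S^3}],
\]
where $G=G_w\cup G_1$ acts on $K=K_w\cup_V-K_1$.

We claim that Lemma \ref{lem:kervaire} applies to the last two terms. The manifold $K$ has the homotopy type of the suspension of $V$, so it is simply connected. Let $K_0\subset K$ be the double, along $V_0$, of
\[
\bigl(V_0\times[0,\infty)\bigr)\cup\bigl(B\times(T,\infty)\bigr).
\]
Then $H_3(K_0)\to H_3(K)$ is the isomorphism $H_2(V_0)\to H_2(V)$, and likewise modulo $2$. The string structures on the two halves of $K_0\times Q$ are isomorphic relative to $V_0\times Q$, since the two diagonal charts are isotopic relative to $V_0$. They are glued by the identity, since the isomorphism of Lemma \ref{lem:same} is relative to $C(W_0)$. Each of them extends over $B\times[0,\infty)\times Q$. So $K_0\times\{\mathrm{pt}\}$ embeds in $B\times\R$ as a string manifold. This proves the claim, and the last two terms vanish.

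The open book of $f\times\id_A$ is $Y\times A$, and its string structure has the stated restrictions by construction. Changing the lift on $V\times\{p\}$ by a class in $H^2_c(V)$ twists $Y\times\{p\}$ by the image of that class in $H^3(Y)$. Every class arises in this way, since $H^3(V)=0$.
\end{proof}

\subsection{The value of the invariant}

\begin{theorem}\label{thm:barbell}
For every $w\in[F,F]$ we have $\kappa(\beta_w)=\mu(w)\,\nu^3$.
\end{theorem}

\begin{proof}
Since $\kappa(f_1)=0$ and $\kappa(f_w)=\kappa(\beta_w)$, we must compute the class in Proposition \ref{prop:scissors}. Give $Y$ and $A$ the string structures obtained by restriction. The structure on $Y\times A$ has the same underlying spin structure as their product. So it is the product twisted by a class $\omega$ which vanishes on both factors. By Lemma \ref{lem:local}(c) and the K\"unneth formula,
\[
\omega=b_1\times a_1+b_2\times a_2+b_3\times a_3
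\]
for some $a_1,a_2\in H^1(A)$ and $a_3\in H^2(A)$.

By Lemma \ref{lem:cubic}(b) and Poincar\'e duality in $Y$, we can choose the lift so that $y_1=y_2=0$. Lemmas \ref{lem:cubic}(a) and \ref{lem:local}(c) then give
\[
\kappa(\beta_w)=\langle a_1a_2a_3,[A]\rangle\,\nu^3 .
\]

On $V\times A_j$, the string structure is a product twisted by the linking class $\omega_0$. Compare the mixed K\"unneth components of $\omega$ and $\omega_0$. We find that, up to sign, $a_1$ and $a_2$ restrict on $A_j$ to the linking numbers with the cuffs, and $a_3$ restricts to the linking number with the circle of $e_j(V)$. In particular, $a_3$ is $\pm1$ on the belt sphere $\sigma\subset\partial W$ of the $1$-handle, which generates both groups $H_2(A_j)$.

Let $\ell\subset\partial W$ be a loop that runs once over the handle and is closed up by a short arc between its feet. It is null-homotopic in $A_1$, and it represents $w$ in $\pi_1A_w=F$. Write $w=\prod_k[u_k,v_k]$. The corresponding surface in $A_w$, together with a disk in $A_1$, gives a map from a closed surface $S$ to $A$. We have
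\[
\langle a_1a_2,[S]\rangle=\pm\sum_k\bigl(a_1(u_k)a_2(v_k)-a_2(u_k)a_1(v_k)\bigr)=\pm\mu(w).
\]
The surface $S$ meets $\sigma$ once. So, for a suitable orientation, $a_3-\mathrm{PD}[S]$ vanishes on both $A_w$ and $A_1$. This difference is therefore Poincar\'e dual to a class from $H_2(\partial W)$. That group is generated by spheres, on which $a_1a_2$ vanishes. Hence $\langle a_1a_2a_3,[A]\rangle=\pm\mu(w)$, as required.
\end{proof}

\begin{corollary}\label{cor:theta}
We have $\kappa(\theta)=\nu^3$. In particular, for any choices, $\hat\theta$ is not pseudo-isotopic to the identity of $\R^5\times\RP^3$ with compact support, and $\theta$ generates a direct summand $\Z/2$ of $\pi_0\Diff^+(S^4)$.
\end{corollary}

\begin{proof}
By \cite[Theorem A]{Kos}, the class $\theta$ is $\beta_{yx}$. This equals $\beta_w$ for $w=x^{-1}yxy^{-1}$, and $\mu(w)=\pm1$. So $\kappa(\theta)=\nu^3$, which is non-zero by (A2). The class $[\hat\theta]$ is invariant under pseudo-isotopy, which gives the second claim. For the last claim, $\pi_0\Diff^+(S^4)$ is abelian, $\theta^2=1$ by \cite{GH,Kos}, and $\Omega_9$ is a vector space over $\Z/2$.
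\end{proof}

\appendix
\section{Homotopy and bordism groups in low degrees}

We collect here the classical results used above. Homotopy groups of spheres are taken from \cite{Toda}, and string bordism groups from \cite{Gia}.

\begin{enumerate}[label=(A\arabic*)]
\item The map $\pi_n^s(X_+)\to\Omega_n(X)$ is an isomorphism for $n\le6$. The group $\Omega_3\cong\Z/24$ is generated by $\nu$, the group $\Omega_6\cong\Z/2$ is generated by $\nu^2$, and $\Omega_4=\Omega_5=\Omega_7=0$. The reduced group $\pi_3^s(\CP^\infty)$ is zero.

\item We have $\pi_8^s\cong(\Z/2)^2$. The group $\pi_9^s\cong(\Z/2)^3$ has a basis containing $\nu^3$ and $\eta\epsilon$, and the image of $J$ is generated by $\eta^2\sigma=\nu^3+\eta\epsilon$. The quotient $\pi_9^s/\operatorname{im}J$ is isomorphic to $\Omega_9$, to $\Theta_9/bP_{10}$ \cite{KM}, and to $\pi_9\,\mathrm{tmf}$ \cite{Hill}. In particular, $\nu^3\neq0$ in $\Omega_9$.

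\item Every homotopy $5$-sphere is diffeomorphic to $S^5$, by \cite{KM} and the $h$-cobordism theorem. Consequently, every compactly supported diffeomorphism of $\R^4$ is pseudo-isotopic to the identity with compact support.

\item A string structure on a $6$-manifold $Z$ is equivalent to a stable framing. If $Z$ is closed, this determines a quadratic refinement of the intersection form on $H_3(Z;\Z/2)$, the Kervaire form. Its value on a class carried by an open subset depends only on that framed open subset. Its Arf invariant vanishes exactly when $[Z]=0$ \cite{KM,Brown}.

\item The group $\pi_5SO(4)\cong(\Z/2)^2$ is generated by the images of $\eta^2\in\pi_5S^3$ under left and right multiplication. The map $\pi_4SO(4)\to\pi_4\mathsf{Map}(S^3,S^3)$ is injective. Indeed, evaluation splits off $\pi_4S^3$ from both sides. What remains is $J\colon\pi_4SO(3)\to\pi_7S^3$, which sends the generator to $\nu'\eta\neq0$.
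\end{enumerate}

\end{document}
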